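# Computing high-frequency Helmholtz solutions at a cost set by the trapped rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the cost of computing scattering data in a smooth heterogeneous medium is controlled by the trapped rays. The ray dynamics defines an exponent $\nu\in[0,d-1]$. Under a polynomial resolvent bound, any point value or far-field value of a scattered plane wave can be computed with error $O(k^{-m})$, for any $m$, from sparse linear systems with $O(k^{\nu+\varepsilon})$ unknowns. These unknowns are coefficients on Gaussian coherent states. The total number of operations is $O(k^{\nu+\varepsilon})$ when the resolvent loses at most a logarithm, and $O(k^{2\nu+\varepsilon})$ in general. We have $\nu=0$ for non-trapping media, with no restriction on caustics, and $\nu<d-1$ for hyperbolic trapping. In the plane, $\nu\le\delta$ if the trapped set is hyperbolic of dimension $1+2\delta$.

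## 1. Introduction

Waves that cross a heterogeneous region many wavelengths wide are expensive to simulate. In radar or seismic imaging, however, one often needs only a short list of numbers, such as the field at a few receivers. This work asks how much it costs to compute one such number accurately.

The model is the Helmholtz equation in dimension $d\ge2$,
$$-k^2\mu u-\nabla\cdot(A\nabla u)=f\quad\text{in }\mathbb R^d,\tag{1.1}$$
with the Sommerfeld radiation condition. The coefficients are smooth, $\mu$ is positive, and $A$ is real, symmetric and positive definite. Both $\mu-1$ and $A-I$ have compact support in the open ball $B_R$. We write $u=R_kf$. The main example is plane-wave scattering,
$$f=(k^2\mu+\nabla\cdot A\nabla)e^{ik\alpha\cdot x},\qquad|\alpha|=1.\tag{1.2}$$

Chaumont-Frelet, Dolean and Ingremeau [CDI] approximate this solution up to $O(k^{-\infty})$ with $O(k^{d-1/2+\varepsilon})$ Gaussian coherent states (GCS), chosen near the characteristic set. A well-conditioned Galerkin method with the same number of unknowns is given in [CIP]. Both works assume a polynomial resolvent bound, which we write as
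$$k\|\chi R_k\chi\|_{L^2\to L^2}\le\Theta,\qquad1\le\Theta\le k^{N},\tag{1.3}$$
where $\chi\in C_c^\infty(\mathbb R^d)$ equals one on $B_R$. For every medium, (1.3) holds outside a set of wavenumbers of arbitrarily small measure [LSW].

We select states according to the motion of the rays. Suppose that nearby rays separate at most like $e^{\Lambda t}$, and that the proportion of rays still in $B_R$ after time $t$ is $O(e^{-\gamma t})$. Let $\nu$ be the best value of
$$d-1-\gamma/\Lambda$$
over such rates, with $\gamma\le(d-1)\Lambda$, and over changes of the time parameter along the rays. Our main result is that, under (1.3), a value of $u$ or of its far field can be computed with error $O(k^{-m})$ using
$$O(k^{\nu+\varepsilon})\ \text{unknowns}\qquad\text{and}\qquad O\big(k^{\nu+\varepsilon}\min\{\Theta,k^{\nu}\}\big)\ \text{operations}.\tag{1.4}$$
The operation count includes selecting the states, assembling the systems and solving them. It is uniform in the incident direction and in the receiver. In particular:

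- Non-trapping media cost $O(k^\varepsilon)$ operations, even on arbitrarily degenerate caustics.
- Hyperbolic trapping requires $O(k^{d-1-c})$ unknowns for some $c>0$.
- In the plane, a hyperbolic trapped set of dimension $1+2\delta$ requires $O(k^{\delta+\varepsilon})$ unknowns.

We now compare (1.4) with other approaches. High-order finite elements use about $k^d$ unknowns [MS]. Boundary elements use about $k^{d-1}$ [GS], but need an explicit Green function. Hybrid numerical-asymptotic methods do much better in special geometries, such as convex obstacles [CGLS].

Ray expansions are classical for non-trapping media [Vai, ER], although their evaluation at caustics is usually treated one singularity type at a time. They also converge for thin hyperbolic trapped sets [I]. In that case, accuracy $k^{-m}$ requires rays of length proportional to $m\log k$, so the exponent in the cost grows with $m$. The exponent in (1.4) does not depend on $m$.

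| | FEM | GCS [CDI, CIP] | BEM | This work |
|---|---|---|---|---|
| Unknowns, up to $k^\varepsilon$ | $k^d$ | $k^{d-1/2}$ | $k^{d-1}$ | $k^\nu$ |
| Heterogeneous media | yes | yes | no | yes |
| Output | whole field | whole field | whole field | individual values |

*Table 1. Sizes of the linear systems.*

The proof has three ingredients. First, unknowns are needed only for rays that remain in $B_R$ up to the Ehrenfest time, in both the past and the future. Second, a thinned lattice of coherent states removes the direction of the flow from the count. Third, the remaining contributions are oscillatory integrals of bounded dimension. We show that every such integral can be evaluated in $O(k^\varepsilon)$ operations, with no assumption on its critical points. For comparison, [GHH] treats general polynomial phases in one variable.

Several ideas come from earlier work. The principle that the trapped set determines the number of resonances is due to Sjöstrand [S], and the exponent $d-1-\gamma/\Lambda$ appears in the resonance count of Dyatlov and Galkowski [DG]. Reductions to an operator on a Poincaré section were introduced by Bogomolny [Bo] and made rigorous by Nonnenmacher, Sjöstrand and Zworski [NSZ]. We locate trapped rays by subdivision, as in [DH]. Our quadrature uses charts in the spirit of Yomdin [Yom] and of Binyamini and Novikov [BN]. To our knowledge, a complexity bound of the form (1.4) is new.

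The results are upper bounds in exact arithmetic. The constants are large, and we make no claim about practical performance.

Section 2 gives the setting and the statements. Section 3 treats damped problems. Section 4 removes the damping and estimates $\nu$. Appendix A contains the quadrature.

## 2. Setting and main results

### 2.1. Notations

Put $\hbar=1/k$. Points of phase space are $z=(x,\xi)$, and $x(z)$ is the position. A quantity is *negligible* if it is $O(\hbar^\infty)$. We use the Weyl quantization $\operatorname{Op}$ and the standard semiclassical calculus [Z].

The coherent state centred at $z=(x_0,\xi_0)$ is
$$\Phi_z(x)=(\pi\hbar)^{-d/4}e^{-|x-x_0|^2/2\hbar}e^{i\xi_0\cdot(x-x_0)/\hbar}.$$
Every $v\in L^2$ satisfies
$$v=(2\pi\hbar)^{-d}\int(v,\Phi_z)\Phi_z\,dz.\tag{2.1}$$
We say that $v$ is *concentrated* on $\Omega\subset\mathbb R^{2d}$ if $v=\int_\Omega c(z)\Phi_z\,dz+O_{L^2}(\hbar^\infty)$ with $\|c\|_{L^1}\le\hbar^{-C}$.

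### 2.2. The rays and the exponent

Let
$$P=-\hbar^2\nabla\cdot A\nabla-\mu,\qquad p=A\xi\cdot\xi-\mu,\qquad\Sigma=\{p=0\}.$$
The trapped set $K\subset\Sigma$ is the union of the bounded trajectories of $p$.

Fix a standard cutoff $\psi_0\in C_c^\infty(B_R\times\mathbb R^d)$ equal to one near $K$. A *time change* is a function $b=\exp(\psi_0\varpi)$, where $\varpi$ is a real polynomial. Let $F^t$ be the Hamiltonian flow of $q=b^2p$. On $\Sigma$, it follows the same rays as the flow of $p$, at a different speed.

Numbers $\Lambda>0$ and $0\le\gamma\le(d-1)\Lambda$ are *admissible* for $b$ if
$$\|dF^t(z)\|\le Ce^{\Lambda|t|}\qquad(z\in\Sigma,\ t\in\mathbb R),\tag{2.2}$$
$$\operatorname{vol}\{z\in\Sigma:\ x(z),\,x(F^tz)\in B_R\}\le Ce^{-\gamma t}\qquad(t\ge0).\tag{2.3}$$
Such numbers always exist, since $\gamma=0$ is allowed. We define
$$\nu=\inf_{b,\gamma,\Lambda}\,(d-1-\gamma/\Lambda).$$

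To quantize the time change, take a real $\chi_0\in C_c^\infty(B_R)$ equal to one over $\operatorname{supp}\psi_0$, and set
$$\mathcal B=1+\chi_0\operatorname{Op}(b-1)\chi_0,\qquad Q=\mathcal BP\mathcal B,\qquad U(t)=e^{-itQ/\hbar}.$$
For small $\hbar$, the operator $\mathcal B$ has a uniformly bounded inverse. The operator $Q$ is self-adjoint with principal symbol $q$, and differs from $-\hbar^2\Delta-1$ only inside $B_R$.

### 2.3. Data and operations

An *oscillatory datum* is a finite sum of functions
$$f(x)=\int_{[0,1]^n}e^{ik\varphi(x,y)}a(x,y)\,dy,\qquad n\ge0.\tag{2.4}$$
Here $\varphi$ is real, $a$ is supported over a fixed compact subset of $B_R$, and $\varphi$ and $k^{-C}a$ range in bounded subsets of $C^\infty$. No non-degeneracy is assumed.

We count arithmetic operations, comparisons, integer parts and elementary functions on real numbers. Evaluating $\mu$, $A$, or the functions in (2.4) at a point also counts as one operation. Algorithms may depend on finitely many constants attached to the medium and to the bounds on the data.

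A quantity is *cheap* if, for all $M$ and $\epsilon>0$, it can be computed with error $O(\hbar^M)$ in $O(\hbar^{-\epsilon})$ operations. A function on $[0,1]^n$ is *tame* if its values are cheap and its $C^j$ norms are $O_j(\hbar^{-C})$, with $C$ independent of $j$. Other boxes are first rescaled to the unit cube. Derivatives of tame functions are tame, by finite differences.

### 2.4. Statement of the results

**Theorem 2.1 (Helmholtz problems).** *Fix $\varepsilon>0$ and $m,N\in\mathbb N$. There is an algorithm with the following property. Given $k\ge k_0$, a number $\Theta$ satisfying (1.3), and oscillatory data $f,g$, it computes $(R_kf,g)$ with error $O(k^{-m})$.*

*It solves a bounded number of linear systems of size $O(k^{\nu+\varepsilon})$, with $O(k^\varepsilon)$ nonzero entries per row. Its total cost is $O(k^{\nu+\varepsilon}\min\{\Theta,k^\nu\})$.*

This follows from a result that needs no resolvent assumption.

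**Theorem 2.2 (Damped problems).** *Let $\gamma,\Lambda$ be admissible for $b$, and put $\nu_0=d-1-\gamma/\Lambda$. Fix $\varepsilon>0$ and $m,N\in\mathbb N$. For $\hbar^N\le s\le1$ and oscillatory data $f,g$, the number $((Q-i\hbar s)^{-1}f,g)$ can be computed with error $O(\hbar^m)$ in*
$$O\big(\hbar^{-\nu_0-\varepsilon}\min\{s^{-1},\hbar^{-\nu_0}\}\big)$$
*operations. The method solves one linear system of size $O(\hbar^{-\nu_0-\varepsilon})$, with $O(\hbar^{-\varepsilon})$ nonzero entries per row.*

The following is proved in Appendix A.

**Theorem 2.3 (Oscillatory integrals).** *Fix $n$. If $\varphi$ and $a$ are tame and $\operatorname{Im}\varphi\ge-C$, then $\int_{[0,1]^n}e^{i\varphi}a$ is cheap.*

Tame phases may have size $\hbar^{-C}$, so the large parameter is included in $\varphi$.

## 3. Proof of Theorem 2.2

Fix a small $\sigma\in(0,1/10)$. In exponents of the form $C\sigma$, the constant depends only on $d$. After a slight increase of $\Lambda$, estimate (2.2) holds on a layer $\{|q|\le\eta_0\}$, by submultiplicativity and uniform continuity. Set
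$$r=\hbar^{1/2-\sigma},\qquad\eta=\hbar^{\sigma/2},\qquad n_*=\Big\lfloor\frac{1/2-2\sigma}{\Lambda}\log\frac1\hbar\Big\rfloor.$$
Thus $re^{\Lambda n_*}\le\hbar^\sigma$.

Trajectories are straight outside $B_R$. For $\varrho\ge R+2$ and $|q|\le\eta_0$, this gives two facts.

- **(C1)** A trajectory that lies in $B_\varrho$ at two times lies there in between.
- **(C2)** If it lies in $B_\varrho$ at times $t\pm1/2$, it lies in $B_{\varrho-c}$ at time $t$. The constant $c>0$ is locally uniform in $\varrho$.

### 3.1. Preliminary results on Gaussian states

We use the classical Gaussian beam expansion [H, CR] in the following form.

**Proposition 3.1 (Gaussian beams).** *Let $z$ have bounded momentum and write $z_t=(x_t,\xi_t)=F^tz$. For every $M$ there are $\omega>0$ and functions*
$$G_{t,z}(x)=a(t,z,x-x_t)\exp\frac i\hbar\Big(S+\xi_t\cdot(x-x_t)+\tfrac12\Gamma(x-x_t)\cdot(x-x_t)\Big)$$
*such that*
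$$\|U(t)\Phi_z-G_{t,z}\|_{L^2}\le C\hbar^Me^{\omega|t|}.$$
*Here $S(t,z)$ is real and $\operatorname{Im}\Gamma(t,z)\ge C^{-1}e^{-\omega|t|}$. The amplitude is a polynomial of bounded degree in its last argument and in $\hbar^{\pm1/4}$.*

*The $(t,z)$-derivatives of order $j$ of $z_t-z$, $S$, $\Gamma$ and the coefficients of $a$ are $O_j(e^{\omega(1+j)|t|})$. These functions are cheap for $|t|\le C\log(1/\hbar)$.*

The last two assertions follow from the construction, which we recall. One translates to $z_t$, rescales by $\sqrt\hbar$, expands the symbol, and iterates Duhamel's formula around its quadratic part. Let $(X,Y)$ solve the linearized equations with data $(I,iI)$. Then
$$\Gamma=YX^{-1},\qquad\operatorname{Im}\Gamma=(XX^*)^{-1},\qquad\|X^{-1}\|\le\|Y\|.$$
The amplitude is built from $dF^t$, $X^{-1}$, $(\det X)^{-1/2}$ and derivatives of the symbol along the ray, using finitely many products and time integrals. Gronwall's inequality gives the derivative bounds. An ODE method of sufficiently high order, with step $\hbar^\epsilon$, shows that these functions are cheap.

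After enlarging $\omega$, Gaussian integration gives, on the same time range,
$$|(G_{t,z},\Phi_{z'})|\le\hbar^{-C}\exp\big(-e^{-\omega|t|}|z'-z_t|^2/C\hbar\big).\tag{3.1}$$
Hence $G_{t,z}$ is concentrated within distance $r$ of $z_t$ whenever $e^{\omega|t|}\le\hbar^{-\sigma}$.

Choose a standard cutoff $\psi\in C_c^\infty(\mathbb R;[0,1])$ equal to one near zero, and put $\Pi=\psi(\hbar^{\sigma-1}Q)$. Fourier inversion gives
$$\Pi=\frac1{2\pi\hbar^\sigma}\int_{|t|\le1/4}\int\psi(\lambda)e^{i\lambda t/\hbar^\sigma}U(t)\,d\lambda\,dt+O(\hbar^\infty),\tag{3.2}$$
and the same formula holds for $\Pi^2$ with $\psi^2$. For bounded momenta, the calculus gives $\|(Q-q(z))^j\Phi_z\|=O_j(\hbar^{j/2})$, as in [CDI]. Therefore
$$\|\Pi\Phi_z\|=O(\hbar^\infty)\quad\text{if }|q(z)|\ge r.\tag{3.3}$$

Take a standard cutoff $\rho\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\rho(t-n)=1$, and define
$$f_0=\int_0^1\rho(t)e^{-st}U(t)f\,dt,\qquad f_1=\int\rho(t)e^{-st}U(t)f\,dt,\qquad g_1=\Pi g.$$
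Writing the resolvent as a Laplace transform, we obtain
$$((Q-i\hbar s)^{-1}f,g)=\frac i\hbar\Big[(f_0,g)+\sum_{n\ge1}e^{-sn}(U(n)f_1,g)\Big].\tag{3.4}$$

Call a family $v_w\in L^2$, with $w$ in a box, *explicit* if for every $M$ it has a representation
$$v_w(x)=\mathbf 1_X(x)\int_{[0,1]^n}e^{i\varphi(w,x,y)}a(w,x,y)\,dy+O_{L^2}(\hbar^M).$$
Here $X$ is a known cube, $\varphi$ and $a$ are tame, $\operatorname{Im}\varphi\ge0$, and $n$ may depend on $M$. By Theorem 2.3, inner products of explicit functions are cheap. So are integrals in $w$ of products of such inner products against a tame weight.

By linearity, we may assume that $f$ and $g$ each consist of one term (2.4).

**Lemma 3.2 (Bounded times).** *The functions $g,f_0,f_1,g_1$ are explicit and concentrated on a fixed compact set. Moreover, $\Pi f_1=f_1+O(\hbar^\infty)$.*

*Proof.* Non-stationary phase shows that $f$ and $g$ are concentrated on a fixed cube. Restrict (2.1) to a slightly larger cube and apply Proposition 3.1 for $|t|\le1$, using (3.2) for $g_1$. This gives the representations, and (3.1) gives the concentration.

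Finally, $f_1=w_s(Q/\hbar)f$, where $w_s$ is bounded in the Schwartz space. The function $(1-\psi(\hbar^\sigma\lambda))w_s(\lambda)$ is uniformly negligible. ∎

Fix $R'\ge R+1$ such that $f_1$ and $g_1$ are negligible outside $B_{R'}$, and put $R_1=R'+3$.

**Lemma 3.3 (Propagation in a tube).** *Let $|t|\le n_*$. Let $\mathcal C$ be a cube of side at most $C\hbar^\sigma e^{-\Lambda|t|}$ that meets $\{|q|\le C\hbar^\sigma\}$. Then $(U(t)\Phi_z)_{z\in\mathcal C}$ is explicit, and $U(t)\Phi_z$ is concentrated within distance $\eta$ of $F^tz$.*

*Proof.* Fix $M$ in Proposition 3.1. Choose $J$, independent of $\hbar$, such that $L=t/J$ satisfies $e^{\omega|L|}\le\hbar^{-\sigma}$.

Let $z_*$ be the centre of $\mathcal C$. For $0\le i\le J$, take a cube $\mathcal C_i$ centred, up to an error $O(\hbar)$, at $F^{iL}z_*$, with side
$$C_1^{\,i+1}\hbar^\sigma e^{-\Lambda(J-i)|L|}.$$
These sides lie between $C_1r$ and $O(\hbar^\sigma)$. If $C_1$ is large, then $\mathcal C\subset\mathcal C_0$, and (2.2) shows that $\mathcal C_{i+1}$ contains the $3r$-neighbourhood of $F^L\mathcal C_i$.

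Let $X_i$ be the spatial projection of $\mathcal C_i$. Define $v_1=\mathbf 1_{X_1}G_{L,z}$ and
$$v_{i+1}=\mathbf 1_{X_{i+1}}(2\pi\hbar)^{-d}\int_{\mathcal C_i}(v_i,\Phi_{z'})G_{L,z'}\,dz'.$$
By (3.1), the expansion (2.1) of $v_i$ may be restricted to $\mathcal C_i$ with negligible error. The spatial cutoffs also cause negligible errors. Thus
$$\|v_{i+1}-U(L)v_i\|\le C\hbar^{M-d-\sigma}\|v_i\|+O(\hbar^\infty).$$
Unitarity gives $\|v_J-U(t)\Phi_z\|=O(\hbar^{M-d-\sigma})$.

The function $v_J$ is an integral of bounded dimension over the cubes $\mathcal C_i$ and $X_i$, and its phase has nonnegative imaginary part. Each derivative of the beam data costs at most $\hbar^{-\sigma}$, while all cubes have side $O(\hbar^\sigma)$. The phase and amplitude are therefore tame after rescaling.

Both claims follow, since $M$ is arbitrary and $\operatorname{diam}\mathcal C_J=o(\eta)$. ∎

**Lemma 3.4 (No return).** *Suppose that $|q(z)|\le r$ and that $(x,\xi)=F^{-n_*}z$ satisfies*
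$$R_1-1\le|x|\le C\log(1/\hbar),\qquad x\cdot\xi\le0.$$
*Then $U(-t)\Phi_z$ is negligible in $L^2(B_{R'})$, uniformly for $n_*\le t\le\hbar^{-C}$.*

*Proof.* By Lemma 3.3, $U(-n_*)\Phi_z$ is concentrated on points $z'=(x',\xi')$ with $|x'|\ge R'+2-o(1)$, $x'\cdot\xi'\le o(1)$ and $|\xi'|=1+o(1)$.

The free backward evolution of $\Phi_{z'}$ for a time $t'\ge0$ is a Gaussian centred at $x'-2t'\xi'$, of width $O(\sqrt\hbar(1+t'))$. Its centre is at distance at least $c(1+t')$ from $B_{R'}$. It is therefore uniformly negligible in $H^2(B_{R'})$. By Duhamel's formula, the true and free evolutions differ by $O((1+t')\hbar^\infty)$. ∎

### 3.2. A thin frame on the energy layer

The vector $\partial_\xi q$ is bounded away from zero on $\Sigma$. We can thus choose cheap functions $\theta_1,\dots,\theta_d\ge0$, with all derivatives bounded, whose sum is one on a layer around $\Sigma$. We require
$$|q|\le\eta_0,\qquad|\partial_{\xi_j}q|\ge c\qquad\text{on }\operatorname{supp}\theta_j.$$

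Put $\tau=\hbar^{2\sigma}$ and $\mathcal H_j=\{z:x_j\in\tau\mathbb Z\}$. Let $\mathcal Z_j\subset\mathcal H_j$ be the lattice whose other $2d-1$ coordinates lie in $\hbar^{1/2+\sigma}\mathbb Z$. We use two measures, each defined on a disjoint union over $j$:

- the surface measure on $\mathcal H_j$ with density $(2\pi\hbar)^{-d}\tau\theta_j$;
- the discrete measure on $\mathcal Z=\bigsqcup_j\mathcal Z_j$ with weights $w_z=(2\pi\hbar)^{-d}\tau\hbar^{(2d-1)(1/2+\sigma)}\theta_j(z)$.

The spacing $\tau$ is much larger than the width of a coherent state. Localization in energy compensates for this.

**Proposition 3.5 (Thin frame).** *For either measure $\mathfrak m$ and all $v,v'\in L^2$,*
$$\int(\Pi v,\Phi_z)\overline{(\Pi v',\Phi_z)}\,d\mathfrak m(z)=(\Pi v,\Pi v')+O(\hbar^\infty)\|v\|\|v'\|.\tag{3.5}$$

*Proof.* The Weyl symbol of the projector onto $\Phi_z$ is a Gaussian. By Poisson summation, the left side is the form of the operator
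$$\sum_j\sum_\kappa\Pi\operatorname{Op}(e^{i\kappa\cdot z}\theta_{j,\kappa})\Pi,\qquad\theta_{j,\kappa}(z)=\pi^{-d}\int\theta_j(z-\sqrt\hbar\,y)e^{-i\sqrt\hbar\,\kappa\cdot y-|y|^2}dy.$$
Here $\kappa$ runs over the dual lattice. In the continuous case, it runs only over the points of that lattice on the $x_j$-axis. The terms with $\kappa=0$ add up to $\Pi^2+O(\hbar^\infty)$, since $\sum_j\theta_j=1$ near $\Sigma$.

The operator $\operatorname{Op}(e^{i\kappa\cdot z}a)$ is $\operatorname{Op}(a)$ multiplied on both sides by a unitary operator. Integration by parts shows that each derivative of $\theta_{j,\kappa}$ is $O(\langle\sqrt\hbar\,\kappa\rangle^{-\infty})$. The terms with $|\kappa|>\hbar^{-1/2-\sigma}$ therefore have a negligible sum.

There remain polynomially many terms, with
$$\kappa\cdot z=\lambda x_j,\qquad\hbar^{-2\sigma}\le|\lambda|\le\hbar^{-1/2-\sigma}.$$
Up to negligible errors, their symbols $a=\theta_{j,\kappa}$ are supported where $\xi$ is bounded and $|\partial_{\xi_j}q|\ge c/2$. Write
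$$W(a)=e^{i\lambda x_j/2}\operatorname{Op}(a)e^{i\lambda x_j/2}.$$
Moving $Q$ through the exponentials shifts its momentum by $\pm\hbar\lambda/2$ in direction $j$. The symbol calculus then gives
$$[Q,W(a)]=\hbar\lambda\,W\big(a\,\partial_{\xi_j}q+O(|\lambda|^{-1}+\hbar|\lambda|)\big)+O(\hbar^\infty),$$
where the error symbol is supported in $\operatorname{supp}a$. Consequently,
$$W(a)=(\hbar\lambda)^{-1}[Q,W(a')]+\hbar^{2\sigma}W(a'')+O(\hbar^\infty),$$
with $a'$ and $a''$ bounded in the same symbol class as $a$.

Multiply on both sides by $\Pi$. We have $Q\Pi=\hbar^{1-\sigma}\psi_1(\hbar^{\sigma-1}Q)$ with $\psi_1\in C_c^\infty$, and $\hbar^{-\sigma}/|\lambda|\le\hbar^\sigma$. Thus $\Pi W(a)\Pi$ is $\hbar^\sigma$ times a bounded sum of terms of the same form, with other compactly supported energy cutoffs, plus a negligible error. Iterating shows that it is negligible. ∎

Define $\mathcal A:L^2\to\ell^2(\mathcal Z)$ by $(\mathcal Av)_z=w_z^{1/2}(\Pi v,\Phi_z)$. Proposition 3.5 gives
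$$\mathcal A^*\mathcal A=\Pi^2+O(\hbar^\infty),\qquad\|\mathcal A\|\le1+O(\hbar^\infty).\tag{3.6}$$

### 3.3. Selecting the states

For $t\in\frac12\mathbb N$ with $t\le n_*$, let $\ell_t$ be the largest power of two not exceeding $\hbar^\sigma e^{-\Lambda t}$. Then $\ell_t\ge r/2$ and $\ell_{n_*}\le Cr$.

Divide each hyperplane of $\mathcal H_j$ into dyadic cubes of side $\ell_t$. At level zero, test all cubes in a sufficiently large fixed compact set. At later levels, test only the cubes contained in those kept at the previous level. Keep a cube if its centre $z$ satisfies
$$|q(z)|\le C_2\ell_t,\qquad|\partial_{\xi_j}q(z)|\ge c/2,\qquad x(F^{\pm t}z)\in B_{R_1}.$$
Here $C_2$ is a large constant, and the tests are made with numerical error $O(\hbar)$. Let $\mathcal Q_t$ be the family of kept cubes.

**Lemma 3.6 (Kept cubes).**

1. *Every $z\in\mathcal H_j\cap\operatorname{supp}\theta_j$ with $|q(z)|\le r$ and $x(F^{\pm t}z)\in B_{R_1-\eta}$ lies in a cube of $\mathcal Q_t$.*
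2. *Every point of a cube of $\mathcal Q_t$ satisfies $|q|\le C\ell_t$ and $x(F^{\pm t}z)\in B_{R_1+\eta}$.*
3. *Each family has $O(\hbar^{-\nu_0-C\sigma})$ members, and all families can be found in $O(\hbar^{-\nu_0-C\sigma})$ operations.*

*Proof.* The image of a cube under $F^{\pm t}$ has diameter $O(\hbar^\sigma)=o(\eta)$. This proves (2). It also proves (1), because (C1) shows that all ancestors of the relevant cube pass their tests.

For (3), move the centre of a kept cube by $O(\ell_t)$ in the $\xi_j$ direction to reach $\Sigma$. Around this point, take the ball of radius $\ell_t$ in the intersection of $\Sigma$ with the hyperplane. Flow this ball for times $|t'|\le c'\tau$, with $c'$ small.

Since $\dot x_j=\partial_{\xi_j}q$, the resulting set has volume at least $c''\tau\ell_t^{2d-2}$ in $\Sigma$. These sets have bounded overlap, and their points lie over $B_{R_1+1}$ at times $\pm t$.

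For $t\ge C$, such a trajectory lies in $B_R$ at times $\pm(t-C)$. By (2.3) and invariance of the Liouville measure, the union has volume $O(e^{-2\gamma t})$. Hence
$$\#\mathcal Q_t\le C\tau^{-1}\ell_t^{-2(d-1)}e^{-2\gamma t}\le C\hbar^{-2d\sigma}e^{2\Lambda\nu_0t}\le C\hbar^{-\nu_0-2d\sigma}.$$
Level zero has $O(\hbar^{-C\sigma})$ tests. Each cube has boundedly many children, each test is cheap, and there are $O(\log(1/\hbar))$ levels. ∎

Let $\mathcal K\subset\mathcal Z$ consist of the lattice points in the cubes of $\mathcal Q_{n_*}$. These index the unknowns. Each cube contains $O(\hbar^{-C\sigma})$ lattice points, so
$$\#\mathcal K=O(\hbar^{-\nu_0-C\sigma}).\tag{3.7}$$

Introduce the coefficients
$$c_t(z)=(\Pi U(t)f_1,\Phi_z)=(f_1,U(-t)\Phi_z)+O(\hbar^\infty),\qquad e_t(z)=(g_1,U(t)\Phi_z).$$

**Lemma 3.7 (Omitted states).** *Let $z\in\mathcal Z\setminus\mathcal K$ satisfy $w_z\ne0$ and $x(F^{n_*}z)\in B_{R_1-\eta}$. Then $c_t(z)$ is negligible, uniformly for $n_*\le t\le\hbar^{-C}$.*

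*Proof.* By (3.3), we may assume $|q(z)|\le r$. Lemma 3.6(1) shows that $F^{-n_*}z$ lies outside $B_{R_1-\eta}$. Its trajectory later enters this ball, so $x\cdot\xi\le0$ at that point, and $|x|=O(\log(1/\hbar))$. Lemma 3.4 applies. ∎

### 3.4. Main proof

We first justify dropping negligible coefficients from the unbounded sums and integrals. By Lemmas 3.2 and 3.3 and by (3.3), the function $U(-t)g_1$ is concentrated in a ball of radius $O(\log(1/\hbar))$ for $0\le t\le n_*$. For either measure, Schur's test bounds the map $v\mapsto(v,\Phi_z)$ from $L^2$ to $L^2(\mathfrak m)$ by $\hbar^{-C}$.

It follows that $e_t$ is negligible in $L^2(\mathfrak m)$ outside a ball of twice that radius. Inside this ball the total weight is polynomial in $\hbar^{-1}$, so pointwise negligible terms may be discarded.

**Step 1. Times shorter than $2n_*$.** The term $(f_0,g)$ in (3.4) is cheap by Lemma 3.2. For $1\le n<2n_*$, put $t=n/2$. Proposition 3.5, with the continuous measure, gives
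$$(U(n)f_1,g)=\int c_t\,\overline{e_t}\,d\mathfrak m+O(\hbar^\infty).$$
By (3.3) and Lemma 3.3, the integrand is negligible unless $|q(z)|\le r$ and $x(F^{\pm t}z)\in B_{R'+1}$. Lemma 3.6(1) therefore restricts the integral to the cubes of $\mathcal Q_t$.

On each such cube, the families $U(\pm t)\Phi_z$ are explicit by Lemma 3.3. The integral over the cube is thus cheap. All these terms together cost $O(\hbar^{-\nu_0-C\sigma})$ operations.

**Step 2. Longer times.** Define a matrix and vectors indexed by $\mathcal K$:
$$\mathsf M=\mathbf 1_{\mathcal K}\mathcal AU(1)\mathcal A^*\mathbf 1_{\mathcal K},\qquad\mathsf c^n=\mathbf 1_{\mathcal K}\mathcal AU(n_*+n)f_1,\qquad\mathsf e=\mathbf 1_{\mathcal K}\mathcal AU(-n_*)g.$$
We claim that, uniformly for $0\le n\le\hbar^{-N-1}$,
$$(U(2n_*+n)f_1,g)=(\mathsf c^n,\mathsf e)+O(\hbar^\infty),\qquad\mathsf c^{n+1}=\mathsf M\mathsf c^n+O(\hbar^\infty).\tag{3.8}$$

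For the first identity, apply (3.5) with the discrete measure. The coefficient $e_{n_*}(z)$ is negligible unless $x(F^{n_*}z)\in B_{R'+1}$. For such a point outside $\mathcal K$, Lemma 3.7 makes the other factor negligible.

For the second identity, (3.6) and $\Pi f_1=f_1+O(\hbar^\infty)$ give
$$\mathcal AU(t+1)f_1=\big(\mathcal AU(1)\mathcal A^*\big)\mathcal AU(t)f_1+O(\hbar^\infty),$$
uniformly in $t$. The entries of the matrix in parentheses are
$$(w_zw_{z'})^{1/2}\,(\Phi_{z'},\Pi^2U(-1)\Phi_z).\tag{3.9}$$
Fix $z\in\mathcal K$. By (3.1) and (3.2), this row is negligible outside the $2r$-neighbourhood of the arc
$$\{F^{-t'}z:\ 3/4\le t'\le5/4\}.$$

By Lemma 3.6(2), (C1) and (C2), the point $F^{n_*-t'}z$ lies over $B_{R_1+\eta-c}$. If $z'$ is within $2r$ of $F^{-t'}z$, then $F^{n_*}z'$ is within $O(\hbar^\sigma)$ of that point. Hence $x(F^{n_*}z')\in B_{R_1-\eta}$. Lemma 3.7 shows that those $z'$ outside $\mathcal K$ contribute negligibly. This proves (3.8).

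By (3.6), $\|\mathsf M\|\le1+O(\hbar^\infty)$. Iterating (3.8) therefore gives $\mathsf c^n=\mathsf M^n\mathsf c^0+O(\hbar^\infty)$ on the stated range. Since $s\ge\hbar^N$, the terms beyond this range are negligible after multiplication by $e^{-sn}$. We obtain
$$\sum_{n\ge2n_*}e^{-sn}(U(n)f_1,g)=e^{-2sn_*}\big((I-e^{-s}\mathsf M)^{-1}\mathsf c^0,\mathsf e\big)+O(\hbar^\infty).\tag{3.10}$$
The inverse has norm $O(1/s)$.

**Step 3. Assembly and solution.** The entries of $\mathsf c^0$ and $\mathsf e$ are cheap by Lemmas 3.2 and 3.3. The entries (3.9) are cheap by (3.2), Proposition 3.1 and Theorem 2.3.

A point $z'\in\mathcal Z_j$ contributing to a row lies within $Cr$ of a point where the slightly extended arc crosses $\mathcal H_j$ with $|\dot x_j|\ge c/2$. There are $O(1/\tau)$ such crossings. They can be located by sampling the arc with step $\tau^2$ and then bisecting. Each crossing accounts for $O(\hbar^{-C\sigma})$ lattice points. After sorting $\mathcal K$, we can thus assemble each row in $O(\hbar^{-C\sigma})$ operations.

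Compute all entries with a sufficiently high polynomial accuracy. The bound $O(1/s)$ on the inverse ensures that the resulting error in (3.4) is $O(\hbar^m)$.

The system in (3.10) can be solved to this accuracy with $O(s^{-1}\log(1/\hbar))$ terms of its Neumann series. Alternatively, conjugate gradients applied to the normal equations terminate in at most $\#\mathcal K$ iterations, in exact arithmetic. Each iteration of either method costs $O(\hbar^{-\nu_0-C\sigma})$ operations.

Taking $\sigma$ and the initial increase of $\Lambda$ small enough proves Theorem 2.2. ∎

## 4. Application to the Helmholtz equation

### 4.1. Removing the damping

If $f$ is an oscillatory datum, so is $\mathcal Bf$, by the integral formula for $\operatorname{Op}(b-1)$. For $\operatorname{Im}\zeta>0$, put
$$\mathcal G(\zeta)=((Q-\zeta)^{-1}\mathcal Bf,\mathcal Bg)=((P-\zeta\mathcal B^{-2})^{-1}f,g).$$

**Lemma 4.1 (Continuation).** *Under (1.3), $\mathcal G$ extends holomorphically to $|\zeta|<c\hbar/\Theta$. It is $O(\hbar^{-C})$ there, and $\mathcal G(0)=k^2(R_kf,g)$.*

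*Proof.* We follow Vodev [Vo]. Let $X(\zeta)=\chi(P-\zeta)^{-1}\chi$. Its boundary value satisfies $\|X(0)\|\le\Theta/\hbar$.

The corresponding free operator $X_0(\zeta)$ extends holomorphically to $|\zeta|<\hbar$, with norm $O(1/\hbar)$ from $L^2$ to the semiclassical space $H^1_\hbar$ (see [DZ]). By Cauchy's estimate, $Y(\zeta)=X_0(\zeta)-X_0(0)$ has norm $O(|\zeta|\hbar^{-2})$ between these spaces for $|\zeta|<\hbar/2$.

Take $\chi_1\in C_c^\infty(B_R)$ equal to one near the heterogeneity. Insert $1=\chi_1(2-\chi_1)+(1-\chi_1)^2$ into the resolvent identity, and compare the exterior factors with the free resolvent. This gives
$$\begin{aligned}X(\zeta)-X(0)={}&\zeta X(\zeta)\chi_1(2-\chi_1)X(0)\\&+\big(1-\chi_1+X(\zeta)[P,\chi_1]\big)Y(\zeta)\big(1-\chi_1-[P,\chi_1]X(0)\big).\end{aligned}$$
Interior elliptic estimates give $\|[P,\chi_1]X(0)\|\le C\Theta$. The operator multiplying $X(\zeta)$ on the right-hand side thus has norm $O(|\zeta|\Theta/\hbar)$. A Neumann series extends $X$ to $|\zeta|<c\hbar/\Theta$, with norm $O(\Theta/\hbar)$.

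Finally, $\mathcal D=\mathcal B^{-2}-1$ is uniformly bounded and satisfies $\mathcal D=\chi\mathcal D\chi$. After decreasing $c$, the formula
$$\mathcal G(\zeta)=\big((1-\zeta X(\zeta)\mathcal D)^{-1}X(\zeta)f,g\big)$$
gives the extension. ∎

*Proof of Theorem 2.1.* Choose $b,\gamma,\Lambda$ with $\nu_0\le\nu+\varepsilon/4$, and put $s_0=\hbar^{\varepsilon/4}/\Theta$. We may assume $\varepsilon<1$. Lemma 4.1 and Taylor's formula give, for each fixed $J$,
$$\mathcal G(0)=\sum_{l=1}^J(-1)^{l-1}\binom Jl\,\mathcal G(i\hbar ls_0)+O(\hbar^{J\varepsilon/4-C}).$$
Choose $J$ so that the remainder is $O(\hbar^m)$. Compute the $J$ values by Theorem 2.2, with $\varepsilon/4$ in place of $\varepsilon$. The stated bounds follow. ∎

### 4.2. Values of the exponent

**Proposition 4.2.**

1. *If $K$ is empty, then $\nu=0$.*
2. *If $K$ is hyperbolic, then $\nu<d-1$.*
3. *If $d=2$ and $K$ is nonempty and hyperbolic, then $\nu\le(\dim_HK-1)/2$.*

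*Proof.* In case (1), the set in (2.3) is empty for large $t$. We may take $\gamma=(d-1)\Lambda$.

Now suppose that $K$ is hyperbolic. A trajectory counted in (2.3) spends all but a bounded time in any prescribed neighbourhood of $K$. The escape rate theorem [BR, Y2] states that (2.3) holds whenever
$$\gamma<-\sup_{\mathfrak n}(h_{\mathfrak n}-\lambda_{\mathfrak n}).\tag{4.1}$$
The supremum is over ergodic probability measures on $K$, with entropy $h_{\mathfrak n}$ and sum of positive Lyapunov exponents $\lambda_{\mathfrak n}$.

This supremum is negative unless $K$ contains an attractor [BR]. An attractor of a volume-preserving flow is both open and closed, whereas $\Sigma$ is connected and unbounded. This proves (2).

For (3), let $\delta_0=\sup_{\mathfrak n}h_{\mathfrak n}/\lambda_{\mathfrak n}$. By Abramov's formula, this number is unchanged by time changes. Young's dimension formula [Y1], applied on a Poincaré section, gives $\dim_HK\ge1+2\delta_0$.

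Let $\phi>0$ be the continuous unstable expansion rate on $K$ for $b=1$, measured in an adapted metric. Polynomial approximation provides a time change with $|b^2\phi-1|\le\epsilon$ on $K$. The new expansion rate is $b^2\phi$.

The derivative of the new flow preserves the flow direction and $dq$. It is block triangular, with two neutral diagonal entries and one area-preserving hyperbolic block. On $K$, it therefore satisfies
$$\|dF^t\|\le C(1+|t|)^2e^{(1+\epsilon)|t|}.$$
Every ray spends a bounded time in $B_R$ away from a fixed neighbourhood of $K$, and derivatives grow linearly outside $B_R$. Submultiplicativity now gives (2.2) with $\Lambda=1+2\epsilon$.

We also have $h_{\mathfrak n}-\lambda_{\mathfrak n}\le-(1-\delta_0)(1-\epsilon)$. Using (4.1) and letting $\epsilon\to0$ gives $\nu\le\delta_0$. ∎

### 4.3. Plane-wave scattering

The source (1.2) is an oscillatory datum with $n=0$. Let $\chi_1\in C_c^\infty(B_R)$ equal one near the heterogeneity. The far field in direction $\alpha'$ is an explicit multiple of $(u,g)$, where
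$$g=[\Delta,\chi_1]e^{ik\alpha'\cdot x}.$$
This is again an oscillatory datum.

For a point $x_0$ near which $\chi_1=1$, take instead
$$g(x)=\chi_1(x)(k/2\pi)^d\int\psi_2(\xi)e^{ik(x-x_0)\cdot\xi}\,d\xi,$$
where the real cutoff $\psi_2$ equals one on a sufficiently large ball. Elliptic regularity and (1.3) show that $(1-\psi_2(\hbar D))\chi_1u$ is negligible in every Sobolev norm. Hence $u(x_0)=(u,g)+O(k^{-\infty})$.

**Corollary 4.3 (Cost of scattering data).** *Fix $\varepsilon>0$ and $m$. A point value or far-field value of the solution to (1.1)–(1.2) can be computed with error $O(k^{-m})$ at the following costs. The bounds are uniform over all directions and over receivers in a compact subset of $B_R$.*

1. *In a non-trapping medium, the cost is $O(k^\varepsilon)$ for all large $k$.*
2. *If $K$ is hyperbolic and $\sup_{\mathfrak n}(h_{\mathfrak n}-\lambda_{\mathfrak n}/2)<0$, the cost is $O(k^{\nu+\varepsilon})$ for all large $k$, with $\nu<d-1$. In particular, if $d=2$ and $K$ is hyperbolic of dimension $1+2\delta<2$, the cost is $O(k^{\delta+\varepsilon})$.*
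3. *In any medium, for large $k$ outside a set of arbitrarily small measure, the systems have size $O(k^{\nu+\varepsilon})$ and the cost is $O(k^{2\nu+\varepsilon})$.*

*Proof.* Apply Theorem 2.1 and Proposition 4.2. In (1), one may take $\Theta=O(1)$ [GSW]. In (2), one may take $\Theta=O(\log k)$ [NZ]. In (3), the bound (1.3) holds by [LSW]. ∎

The pressure condition in (2) is used only to bound $\Theta$. Any estimate $\Theta=k^{o(1)}$ gives the same conclusion. Spectral gaps without this condition are known for several two-dimensional problems [BD, Vac].

## 5. Conclusion

For individual scattering data, the exponent $d-1/2$ of [CDI] can be replaced by the dynamical exponent $\nu$. The unknowns are coherent states on rays that survive for the Ehrenfest time in both directions. Every other contribution reduces to oscillatory integrals that can be evaluated cheaply.

Several questions remain. (i) We prove no matching lower bound. In dimension three and higher, anisotropic cubes may give a smaller exponent. (ii) The algorithm is a high-frequency method, and we have not proved that it converges at fixed $k$. (iii) The bound $k^{2\nu+\varepsilon}$ uses finite termination of conjugate gradients, and therefore exact arithmetic. (iv) Obstacles and interfaces would require a treatment of diffracted rays.

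## Appendix A. Fast evaluation of oscillatory integrals

Let $\mathbb D=\{t\in\mathbb C:|t|<2\}$. A *chart* is a map $\Psi$, holomorphic and uniformly bounded on $\mathbb D^n$, with the following properties:

- it maps $[0,1]^n$ injectively into itself and is cheap there;
- the component $\Psi_i$ depends only on $t_1,\dots,t_i$;
- $|\partial_{t_i}\Psi_i|\ge\hbar^C$ on $\mathbb D^n$, and this derivative is positive on the real cube.

We repeatedly use the following observation. Suppose that $H$ is holomorphic and $\hbar^C\le|H|\le\hbar^{-C}$ on $\mathbb D^n$. The gradient estimate for $\log|H|$ gives $|\nabla\log H|=O(\log(1/\hbar))$ on smaller polydiscs. Fix $\epsilon_0>0$. After dividing the real cube into $O(\log^n(1/\hbar))$ equal cubes and rescaling each one, we have
$$|H(t)-H(0)|\le\epsilon_0|H(0)|\quad\text{on }\mathbb D^n.\tag{A.1}$$
All numerical comparisons below allow a constant factor of slack.

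**Lemma A.1 (Charts avoiding a polynomial).** *Let $V$ be a real polynomial on $\mathbb R^n$ of degree at most $D$, whose largest coefficient has modulus between $\hbar^C$ and $\hbar^{-C}$. For every $M$ and $\epsilon>0$, one can construct in $O(\hbar^{-\epsilon})$ operations a family of $O(\log^{C'}(1/\hbar))$ charts such that:*

- *their images have disjoint interiors and cover $[0,1]^n$ up to measure $O(\hbar^M)$;*
- *$|V\circ\Psi|\ge\hbar^{C'}$ on $\mathbb D^n$ for every chart $\Psi$.*

*Proof.* We argue by induction on $n$, the case $n=0$ being trivial. Write $y=(y',y_n)$.

**Step 1. Separating the roots.** The Remez inequality [BG] provides a power $\delta$ of $\hbar$ such that $\{|V|\le C_3\delta\}\cap[0,1]^n$ has measure $O(\hbar^M)$ for each fixed $C_3$. Put
$$\widetilde V=V+\delta y_n^{D+1}+c_0,\qquad\Xi=y_n(y_n-1)\widetilde V.$$
Let $V_1(y')$ be the discriminant of $\Xi$ in $y_n$.

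As a function of $c_0$, the number $V_1(0)$ is a polynomial of degree $D+4$, with leading coefficient $\pm(D+1)^{D+1}\delta^D$. By Lagrange interpolation, one of $D+5$ equally spaced values $c_0\in[0,\delta]$ gives $|V_1(0)|\ge c\delta^{2D+4}$. Choose this value and apply the induction hypothesis to $V_1$.

Over each resulting chart $\Psi'$, the roots of $\Xi$ are simple. They are therefore holomorphic functions $\zeta_i(t')$ on $\mathbb D^{n-1}$, and they include the constants $0$ and $1$. They are bounded by a power of $\hbar^{-1}$, so the lower bound on the discriminant gives
$$\hbar^C\le|\zeta_i-\zeta_j|\le\hbar^{-C}\qquad(i\ne j).$$
Subdivide until every difference satisfies (A.1), with $\epsilon_0$ small in terms of $D$.

The roots are cheap to compute, and (A.1) determines their labels. Indeed, along a cycle of a permutation relating two admissible labellings, the displacements sum to zero and differ by at most $C\epsilon_0$ times the diameter of the cycle. For small $\epsilon_0$, the cycle must be trivial.

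The family of roots is also invariant under $\zeta\mapsto\zeta^*$, where $\zeta^*(t')=\overline{\zeta(\overline{t'})}$.

**Step 2. Dividing the fibres.** At $t'=0$, take the maximal dyadic intervals $I\subset[0,1]$ whose length is at most $1/20$ of their distance to the roots. That distance is at most $41|I|$.

Keep the intervals of length at least $\hbar^{M_1}$, where $M_1\ge M$ and $\hbar^{M_1}$ is much smaller than the separation of the roots. There are $O(\log(1/\hbar))$ such intervals. The omitted part lies within $O(\hbar^{M_1})$ of the real roots.

For each endpoint $e$, choose a nearest root $\zeta_i(0)$ and define
$$e(t')=e+\tfrac12(\zeta_i+\zeta_i^*)(t')-\tfrac12(\zeta_i+\zeta_i^*)(0).$$
This function is holomorphic, and real on the real cube. Apply (A.1) to $\zeta_i-\zeta_j$ and $\zeta_i^*-\zeta_j$. Since $\zeta_i(0)$ is nearest to $e$, we obtain, for every $j$,
$$\big|e(t')-\zeta_j(t')-(e-\zeta_j(0))\big|\le2\epsilon_0|e-\zeta_j(0)|.\tag{A.2}$$

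For a kept interval $I=[e,e']$, it follows that $e'(t')-e(t')$ differs from $|I|$ by at most $|I|/2$. The endpoints of an omitted interval move rigidly with the nearby real root. Thus the moving intervals keep their order and cover $[0,1]$ up to length $O(\hbar^{M_1})$.

**Step 3. The charts.** For each kept interval, define
$$\Psi(t',t_n)=\big(\Psi'(t'),\ e(t')+t_n(e'(t')-e(t'))\big).$$
By (A.2), each factor $|\Psi_n-\zeta_j|$ lies between $\frac12|e-\zeta_j(0)|$ and $\frac32|e-\zeta_j(0)|$ on $\mathbb D^n$. Taking the root $\zeta_j=0$ shows that $\Psi$ is bounded.

Taking the product over the roots of $\widetilde V$ shows that $|\widetilde V\circ\Psi|$ is comparable to a constant on $\mathbb D^n$. Also, $|(\widetilde V-V)\circ\Psi|\le C\delta$. Hence either $|V\circ\Psi|\ge\delta$ throughout $\mathbb D^n$, or the real image lies in $\{|V|\le C_3\delta\}$. Discarding the charts of the second kind removes a set of measure $O(\hbar^M)$. ∎

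*Proof of Theorem 2.3.* We use induction on $n$, the case $n=0$ being immediate. Fix $\epsilon>0$ and a target accuracy $\hbar^M$.

Divide the cube into cubes of side about $\hbar^\epsilon$. On each one, interpolate $\varphi$ and $a$ by polynomials of sufficiently high fixed degree. Tameness makes the interpolation error smaller than any prescribed power of $\hbar$. We are left with $O(\hbar^{-n\epsilon})$ integrals whose phases and amplitudes are polynomials with coefficients $O(\hbar^{-C})$. The imaginary parts of the phases remain bounded below.

If every coefficient of $\partial_n\varphi$ has modulus at most one, use the identity chart and the slow case below. Otherwise, apply Lemma A.1 to $V=(\operatorname{Re}\partial_n\varphi)^2+(\operatorname{Im}\partial_n\varphi)^2$. Choose the uncovered measure small enough for its contribution to be below the target accuracy.

On a chart, put
$$\widetilde\varphi=\varphi\circ\Psi,\qquad\widetilde a=(a\circ\Psi)\det d\Psi.$$
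These functions are holomorphic and polynomially bounded on smaller polydiscs. Since $\partial_n\varphi$ is a factor of $V$, the derivative
$$\partial_{t_n}\widetilde\varphi=(\partial_{t_n}\Psi_n)\,(\partial_n\varphi)\circ\Psi$$
has polynomial upper and lower bounds. After the subdivision (A.1), it differs from a constant $\lambda$ by at most $|\lambda|/2$ on $\mathbb D^n$.

*Fast case: $|\lambda|\ge\hbar^{-\epsilon}$.* Integrate by parts $J$ times in $t_n$. By Cauchy's estimates, the remainder is $O(\hbar^{J\epsilon-C})$, which is below the target accuracy for large $J$. The boundary terms are integrals in $n-1$ variables with tame amplitudes. Their phases are restrictions of $\widetilde\varphi$ to faces of the real cube, so they are tame with imaginary parts bounded below.

*Slow case: $|\partial_{t_n}\widetilde\varphi|\le C\hbar^{-\epsilon}$ on $\mathbb D^n$.* Divide the $t_n$ interval into $O(\hbar^{-\epsilon})$ intervals $[t^-,t^+]$ of length at most $\hbar^\epsilon$. On each one, the inner integral equals
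$$e^{i\widetilde\varphi(t',t^-)}\int_{t^-}^{t^+}e^{i(\widetilde\varphi(t',t_n)-\widetilde\varphi(t',t^-))}\,\widetilde a(t',t_n)\,dt_n.$$
The exponent inside the integral is bounded on the complex polydisc. This integral is therefore holomorphic in $t'$, polynomially bounded, and cheap by ordinary high-order quadrature. It is a tame amplitude.

In both cases the induction hypothesis applies. The total cost is $O(\hbar^{-(n+3)\epsilon})$, and $\epsilon$ is arbitrary. ∎
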